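\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\TT{\mathbb{T}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\Hom{\operatorname{Hom}}
\def\Ker{\operatorname{Ker}}
\def\Pic{\operatorname{Pic}}
\def\im{\operatorname{Im}}
\def\tr{\operatorname{tr}}

\title[Deformation classes on the six-sphere]{Infinitely many deformation classes of complex structures on the six-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

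\begin{abstract}
We show that the six-sphere carries infinitely many complex structures, no two of which are deformation equivalent. The examples are fibered over $\PP^1$ by complex tori, and their canonical bundle is the pullback of $\cO(-e)$. The main point is that, for $e\geq 3$, such a fibration survives every deformation, small or large.
\end{abstract}
\maketitle

\section*{Introduction}

In 2026, Claude and Alp\"oge \cite{AC} constructed a complex structure on $S^6$ in the following way. One starts from a family of two-dimensional complex tori over the projective line with three points removed. Two of the punctures are filled by multiple fibers and the third by a toric degeneration, and the resulting threefold turns out to be a homotopy sphere. An account of this construction is given by Engel \cite{Engel}. We will call any complex manifold diffeomorphic to $S^6$ a \textsl{complex six-sphere}. Further examples were soon found, among others by Viaclovsky \cite{V1} and by Liu and Rollenske \cite{LR}. By changing the complex structure of the fibers with a comb construction, Viaclovsky \cite{V2} obtained complex six-spheres whose Kuranishi spaces have arbitrarily large dimension.

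With existence settled, the first question of classification is whether all complex six-spheres are deformations of one another. Topology gives no help: the Chern classes are always the same, and any two almost complex structures on $S^6$ which induce the same orientation are homotopic. Analytic invariants, such as the dimension of the Kuranishi space or of a space of sections, are a priori only semicontinuous. They can separate irreducible components of the moduli space, but they do not prevent those components from meeting. As far as we know, the question has remained open.

We prove here that there are infinitely many deformation classes. Say that a threefold $X$ has \textsl{type $e$} if there is a holomorphic map $f\colon X\to\PP^1$ whose general fiber is a complex torus and such that $K_X\cong f^*\cO(-e)$. Our main result, Theorem~\ref{main}, is that complex six-spheres of type $e$ exist for infinitely many $e\geq 3$, and that every manifold deformation equivalent to one of them again has type $e$. Thus $h^0(K_X^{-1})=e+1$ is constant on each of these deformation classes. We do not determine which $e$ occur, or how many classes there are of a given type.

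The argument borrows from several sources. The plan for building a sphere, with one totally degenerate fiber and a twist which makes the fibers homologous to zero, is that of \cite{AC}. The degenerate fibers are Mumford's \cite{Mumford}. We make $e$ large by adding rational curves to the period map, as in the comb construction of \cite{V2}, but we do so by an approximation argument in the spirit of Donaldson \cite{Donaldson} and Gournay \cite{Gournay}. Deformations of smooth torus fibrations over curves were studied by Catanese \cite{Catanese}. Finally, to control limits we adapt the method of generic twists of Campana, Demailly and Peternell \cite{CDP}. Their conclusion that a complex six-sphere has no nonconstant meromorphic functions is contradicted by \cite{AC}, so we quote nothing from their paper and prove what we need.

Section 1 contains two general facts about threefolds of type $e$. In Section 2 we construct the degenerate fibers. This material is familiar for abelian varieties, but our tori have no polarization, and so we include the proofs. Section 3 produces complex six-spheres of arbitrarily large type. In Section 4 we show that having type $e\geq 3$ is both an open and a closed condition in families of complex six-spheres. Section 5 compares the result with the situation for almost complex structures.

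\section{Some preliminaries on torus fibrations}

Throughout, $\Lambda=\Z^4$, a \textsl{plane} is a complex subspace of dimension two, and $\Theta$ denotes a holomorphic tangent sheaf. Homology has integer coefficients. We use Grauert's coherence and semicontinuity theorems freely; see \cite{BS}.

A plane $F\subseteq\Lambda_\C$ is \textsl{opposed} if $F\oplus\overline F=\Lambda_\C$, or equivalently if $F\cap\Lambda_\R=0$. In this case $\Lambda_\R\cong\Lambda_\C/F$ acquires a complex structure, and $T_F=\Lambda_\C/(F+\Lambda)$ is a complex torus. The opposed planes form an open subset $GL_4(\R)/GL_2(\C)$ of the Grassmannian. It has two components, one for each orientation of $\Lambda_\R$, and each is homotopy equivalent to $S^2$.

The family of the $T_F$ is versal at every point. Hence the deformations of a two-dimensional torus are unobstructed, and its infinitesimal deformations have trivial relative canonical bundle. We have
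$$H^1(T_F;\cO)=F^*,\qquad H^q(T_F;\Theta)=\textstyle\bigwedge^qF^*\otimes(\Lambda_\C/F).$$
The Kodaira-Spencer class of a family $z\mapsto F_z$ is its derivative, an element of $\Hom(F_z,\Lambda_\C/F_z)$, and so it has a \textsl{rank}. Recall also that a compact complex surface with trivial canonical bundle and $b_1=4$ is a torus \cite[Chapter VI]{BHPV}.

\begin{definition}
A compact connected complex threefold $X$ has \textsl{type $e$} if there is a holomorphic map $f\colon X\to\PP^1$ whose general fiber is a complex torus and such that $K_X\cong f^*\cO(-e)$.
\end{definition}

All fibers of such an $f$ are connected and $f_*\cO_X=\cO_{\PP^1}$. For every regular value $b$, the fiber $T_b=f^{-1}(b)$ is a torus. If $e\geq 0$, then $h^0(X;K_X^{-1})=e+1$, so that $e$ depends only on $X$.

\begin{lemma}\label{det}
Let $z\mapsto F_z$ be a holomorphic family of opposed planes, and let $\Omega_z$ be a nonzero holomorphic $2$-form on $T_{F_z}$ depending holomorphically on $z$. Set $v(z)=\int\Omega_z\wedge\overline\Omega_z$. If the Kodaira-Spencer class at $z=0$ has rank at most one, then $\partial_z\partial_{\bar z}(-\log v)(0)\geq 0$.
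\end{lemma}

\begin{proof}
Choose a basis $a_1,a_2$ of $F_0$, and let $(x,y)\in\C^2\times\C^2$ be the coordinates on $\Lambda_\C$ for the basis $a_1,a_2,\bar a_1,\bar a_2$. Then $F_z=\{y=Z(z)x\}$ with $Z(0)=0$, and $C=Z'(0)$ is the matrix of the Kodaira-Spencer class. The holomorphic $1$-forms on $T_{F_z}$ are spanned by the two components of $y-Zx$, and their conjugates are the components of $x-\overline Zy$. Taking the wedge product of all four gives
$$v(z)=|h(z)|^2\det(1-Z\overline Z),$$
where $h$ is holomorphic and nowhere zero. Thus $\partial_z\partial_{\bar z}(-\log v)(0)=\tr(C\overline C)$. If $C=u\cdot{}^tw$ for column vectors $u$ and $w$, then $\tr(C\overline C)=|{}^tw\cdot\bar u|^2\geq 0$.
\end{proof}

\begin{proposition}\label{rank}
If $X$ has type $e\geq 3$, then the Kodaira-Spencer class of $f$ has rank two on a nonempty open set of regular values.
\end{proposition}

\begin{proof}
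Suppose that the rank is at most one at every regular value. Since $K_{X/\PP^1}\cong f^*\cO(2-e)$, a local frame $\sigma$ of $\cO(2-e)$ gives a nonzero $2$-form on each smooth fiber. Define $\|\sigma\|^2$ to be the corresponding integral $v$. By Lemma~\ref{det}, $-\log v$ is subharmonic away from the critical values.

Let $z$ be a coordinate centered at a critical value. Near a general point of the fiber there are coordinates $x_1,x_2,x_3$ with $z\circ f=x_1^m$. On the nearby fibers, $\sigma$ is a unit times $x_1^{1-m}dx_2\wedge dx_3$ in this chart. Integrating over the chart alone shows that $v$ is bounded below by a positive constant. Hence $-\log v$ is bounded above, and it extends subharmonically across $z=0$. Thus $\cO(2-e)$ has a singular Hermitian metric with nonnegative curvature current, which forces $e\leq 2$.
\end{proof}

The second fact is an analytic form of a theorem of Raynaud \cite{Raynaud}. It will spare us any study of the singular fibers.

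\begin{lemma}\label{torsionfree}
If $X$ has type $e$, then $R^1f_*\cO_X$ is torsion free.
\end{lemma}

\begin{proof}
Let $\Delta$ be a small disk around $b\in\PP^1$, let $U=f^{-1}(\Delta)$, and let $\eta\in H^0(\Delta;R^1f_*\cO_X)=H^1(U;\cO)$ be supported at $b$. Since $\Delta-\{b\}$ is Stein, $\eta$ restricts to zero on $U-f^{-1}(b)$. So for every $c\in\C$ the line bundle $L_c=\exp(c\eta)$ is trivial there. The sheaf $f_*L_c$ is coherent and torsion free of rank one, hence free. A generator is a section of $L_c$ with no zeros outside $f^{-1}(b)$. Thus $L_c$ is the line bundle of a divisor supported on $f^{-1}(b)$.

There are only countably many such divisors. The kernel of $\exp$ is also countable, because $U$ is the interior of a compact manifold with boundary. Hence $\C\eta$ is countable, and so $\eta=0$.
\end{proof}

\begin{corollary}\label{detect}
Let $X$ have type $e$ and let $m\geq 0$. If a class in $H^1(X;f^*\cO(m))$ restricts to zero on $T_b$ for all $b$ in a nonempty open set of regular values, then it is zero.
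\end{corollary}

\begin{proof}
As $H^1(\PP^1;\cO(m))=0$, the class is a section of the locally free sheaf $R^1f_*\cO_X\otimes\cO(m)$. Its value at a regular value $b$ is its restriction to $T_b$.
\end{proof}

\section{The degenerate fibers}

\subsection{Notation}
In this section, $N$ is a nonzero endomorphism of $\Lambda$ such that $N^2=0$ and $W_0=N\Lambda$ is a primitive sublattice. Let $W_1=\Ker N$, and let $k\in\{1,2\}$ be the rank of $W_0$. Thus $N$ identifies $\Lambda/W_1$ with $W_0$. We fix a norm on $W_{0,\R}$.

Let $q$ be the coordinate on the unit disk. For $q\neq 0$, put $\tau=\log q/2\pi i$ and
$$\Lambda_q=\{x+\tau Nx:x\in\Lambda\}\subseteq\Lambda_\C.$$
The $\Lambda_q$ form a local system with monodromy $1+N$, and the trivial bundle with fiber $\Lambda_\C$ is its canonical extension. A plane is \textsl{opposed at $q$} if it meets the real span of $\Lambda_q$ only in $0$.

\subsection{The limiting plane}

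\begin{definition}
A plane $F\subseteq\Lambda_\C$ is \textsl{admissible} if, as real vector spaces,
$$\Lambda_\C=F\oplus W_{1,\R}\oplus iW_{0,\R}.$$
\end{definition}

This is an open condition. For admissible $F$, let $\ell_F\colon\Lambda_\C\to W_{0,\R}$ be the real linear map which vanishes on $F\oplus W_{1,\R}$ and sends $iv$ to $v$ for $v\in W_{0,\R}$. On $\Lambda_\R$ we can write $\ell_F=A_F\circ N$, where $A_F$ is an endomorphism of $W_{0,\R}$ depending continuously on $F$. Then
\begin{equation}\label{log}
\ell_F(x+\tau Nx)=(\im\tau+A_F)Nx\qquad(x\in\Lambda_\R).
\end{equation}
The next lemma lets the term $\im\tau=-\log|q|/2\pi$ do the work of a polarization. This technique is used in weight three by Friedman \cite[\S3]{Friedman}.

\begin{lemma}\label{limit}
{\rm(i)} If $F$ is admissible and $\im\tau>\|A_F\|$, then $F$ is opposed at $q$.

\smallskip\noindent
{\rm(ii)} There is an admissible plane with $A_F=0$. If $k=1$, it can be chosen to induce either orientation of the local system.
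\end{lemma}

\begin{proof}
(i) If $x$ is real and $x+\tau Nx\in F$, then $Nx=0$ by \eqref{log}. Hence $x\in F\cap W_{1,\R}=0$.

(ii) Write $W_{1,\R}=W_{0,\R}\oplus P$ and $\Lambda_\R=W_{1,\R}\oplus P'$. If $k=2$, then $P=0$ and we take $F=P'_\C$. If $k=1$, we take $F=P'_\C\oplus l$, where $l\subseteq P_\C$ is a line with $l\neq\bar l$. Replacing $l$ by $\bar l$ reverses the orientation.
\end{proof}

\subsection{A normal crossings model}

\begin{proposition}\label{model}
Let $q\mapsto F_q$ be a holomorphic family of planes with $F_0$ admissible. Over a small disk $\Delta$, the family of tori $\Lambda_\C/(F_q+\Lambda_q)$, $q\neq 0$, extends to a proper holomorphic map $Y\to\Delta$, where $Y$ is a smooth threefold, with the following properties.
\begin{enumerate}
\item[\rm(i)] The central fiber $Y_0$ is reduced with normal crossings. Its Euler characteristic is $0$ if $k=1$ and $2$ if $k=2$.
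\item[\rm(ii)] The zero section extends over $\Delta$. The identification of the vertical tangent spaces with $\Lambda_\C/F_q$ extends to an isomorphism of vector bundles over $Y'=Y-\operatorname{Sing}Y_0$.
\item[\rm(iii)] If $T$ is a smooth fiber, then $\Lambda=\pi_1(T)\to\pi_1(Y)$ is surjective with kernel $W_0$, and $H_2(T)\to H_2(Y)$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
Shrink $\Delta$ so that every $F_q$ is admissible and $\im\tau\geq\max(1,2\|A_{F_q}\|)$. The groups $G_q=\Lambda_\C/(F_q+W_1)$ form a holomorphic family $G\to\Delta$. By admissibility there is a diffeomorphism
\begin{equation}\label{product}
G\cong(W_{1,\R}/W_1)\times W_{0,\R}\times\Delta,
\end{equation}
whose second component $\ell$ is induced by the $\ell_{F_q}$. Each $G_q$ contains $\TT=W_{0,\C}/W_0\cong(\C^*)^k$ as a closed subgroup. The quotient $G_q/\TT$ is an elliptic curve if $k=1$ and a point if $k=2$.

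Choose a basis of $W_0$. Triangulate $W_{0,\R}$ by unit intervals if $k=1$, and by unit squares cut along parallel diagonals if $k=2$. The cones over the cells of $W_{0,\R}\times\{1\}$ form a fan, which defines a smooth toric variety $Z$, locally of finite type, together with a function $q\colon Z\to\C$. The chart of the vertex $0$ is $\TT\times\C$. Each $k$-simplex gives a chart $\C^{k+1}$ on which $q=z_0\cdots z_k$. For $v\in W_0$, the map $(y,q)\mapsto(y+\tau v,q)$ extends to an automorphism $S_v$ of $Z$, since the triangulation is invariant under $W_0$.

Let $\widetilde Y=(G\times_\Delta Z|_\Delta)/\TT$, where $\TT$ acts antidiagonally. This is a smooth threefold. It contains $G$ as an open subset and coincides with $G$ where $q\neq 0$. For $x\in\Lambda$, let $\gamma_x$ be the composition of $S_{Nx}$ with translation by the section $x$ of $G$. This defines an action of $\Lambda/W_1$ on $\widetilde Y$, and for $q\neq 0$ the map $\gamma_x$ is translation by $x+\tau Nx$.

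To study the action, consider the function $\rho=\ell/\im\tau$ on $\{q\neq 0\}$. Every point of $\widetilde Y$ is represented by a pair $(g,z)$ with $\ell(g)=0$, uniquely up to the maximal compact subgroup of $\TT$. For such a pair, and any $k$-simplex, the numbers $\log|z_j|/\log|q|$ are the barycentric coordinates of $\rho$. This has two consequences.
\begin{enumerate}
\item[(a)] The function $\rho$ is bounded near every point of $\widetilde Y$. Indeed, upper bounds for the $|z_j|$ give lower bounds for the barycentric coordinates, whose sum is $1$.
\item[(b)] A subset of $\{q\neq 0\}$ on which $\rho$ is bounded, and which lies over a compact subset of $\Delta$, is relatively compact in $\widetilde Y$. Indeed, it is covered by the regions $\{|z_j|\leq 1\}$ of finitely many simplices.
\end{enumerate}
By \eqref{log}, $\gamma_x$ translates $\rho$ by $(1+A_{F_q}/\im\tau)Nx$, a vector whose norm lies between $\frac12\|Nx\|$ and $\frac32\|Nx\|$. Since $\{q\neq 0\}$ is dense, (a) shows that the action is properly discontinuous. It is then free, because $\Lambda/W_1$ is torsion free. Let $Y$ be the quotient. Every orbit in $\{q\neq 0\}$ has a point at which $\rho$ lies in a fixed bounded set. So (b) and density show that $Y\to\Delta$ is proper.

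The strata of $Y_0$ correspond to the cells of the triangulation modulo $W_0$, and a cell of dimension $j$ gives a $(\C^*)^{k-j}$-bundle over $G_0/\TT$. The only strata with nonzero Euler characteristic are the two points coming from the two triangles when $k=2$. This proves (i). There is a single orbit of vertices, so $G\to Y'$ is a surjective local isomorphism which identifies $G_0$ with $Y_0\cap Y'$. This proves (ii).

For (iii), note that $\operatorname{Sing}Y_0$ has real codimension four in $Y$. Removing it does not change $\pi_1$, $H_1$ or $H_2$, so we may work with $Y'$. Let $Y^*=Y-Y_0$. The group $\pi_1(Y^*)$ is generated by $\Lambda$ and by a loop $\mu$ in the zero section, and it surjects onto $\pi_1(Y')$, where $\mu$ becomes trivial. The Wang sequence gives $H_1(Y^*)=\Lambda/W_0\oplus\Z\mu$ and an exact sequence
$$H_2(T)\to H_2(Y^*)\to W_1\to 0.$$
The Gysin sequence of the smooth divisor $G_0\subseteq Y'$ is
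$$H_1(G_0)\to H_2(Y^*)\to H_2(Y')\to H_0(G_0)\to H_1(Y^*)\to H_1(Y')\to 0.$$
The generator of $H_0(G_0)$ maps to $\mu$. Hence $\pi_1(Y')=H_1(Y')=\Lambda/W_0$, and $H_2(Y^*)\to H_2(Y')$ is surjective. By \eqref{product}, the composition $W_1=H_1(G_0)\to H_2(Y^*)\to W_1$ is the identity up to sign. Thus $H_2(Y^*)$ is generated by the images of $H_2(T)$ and of $H_1(G_0)$, and the second of these dies in $H_2(Y')$.
\end{proof}

\section{The examples}

\subsection{The monodromy}
Let $u_1,\dots,u_4$ be the standard basis of $\Lambda$, and let $E_{ij}$ send $u_j$ to $u_i$ and the other basis vectors to $0$. Define $U_i=1+N_i$, where
\begin{gather*}
N_1=E_{12}+E_{34},\qquad N_2=E_{31}-E_{34},\qquad N_3=-E_{31},\\
N_4=E_{23},\qquad N_5=-E_{23},\qquad N_6=-E_{12}.
\end{gather*}
Each $N_i$ is as in \S2.1. The rank of $N_1$ is two, and the other $N_i$ have rank one.

\begin{lemma}\label{matrices}
{\rm(i)} $U_1U_2\cdots U_6=1$.

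\smallskip\noindent
{\rm(ii)} $\sum_iN_i\Lambda$ is spanned by $u_1,u_2,u_3$.

\smallskip\noindent
{\rm(iii)} For every prime $p$, no nonzero vector of $\Lambda/p\Lambda$ is fixed by all the $U_i$.

\smallskip\noindent
{\rm(iv)} The images of the $\bigwedge^2U_i-1$ span $\bigwedge^2\Lambda$.
\end{lemma}

\begin{proof}
We have $U_1=(1+E_{12})(1+E_{34})$ and $U_2=(1-E_{34})(1+E_{31})$. Hence $U_1U_2U_3=U_6^{-1}$, while $U_4U_5=1$. Part (ii) is clear. If $N_1x=N_3x=N_4x=0$ modulo $p$, then $x_2=x_4=0$, $x_1=0$ and $x_3=0$, which gives (iii). For (iv), the matrix $U_3$ produces $u_3\wedge u_2$ and $u_3\wedge u_4$, the matrix $U_4$ produces $u_2\wedge u_1$ and $u_2\wedge u_4$, and $U_6$ produces $u_1\wedge u_3$ and $u_1\wedge u_4$.
\end{proof}

Fix a closed round disk $D\subseteq\PP^1$, points $p_1,\dots,p_6$ in its interior, and a base point $b_0\in\partial D$. Choose standard positively oriented loops $\lambda_i$ at $b_0$ around the $p_i$, such that running through $\lambda_6,\dots,\lambda_1$ in this order is homotopic to $\partial D$. By Lemma~\ref{matrices}(i), there is a local system on $B^*=\PP^1-\{p_1,\dots,p_6\}$ with fiber $\Lambda$ at $b_0$ whose parallel transport along $\lambda_i$ is $U_i$. Let $\cV$ be the canonical extension to $\PP^1$ of the associated flat bundle. Near $p_i$ we use the notation of \S2.1, with a coordinate $q$ scaled so that the unit disks around the $p_i$ are disjoint and lie in $D$. Set $D_i=\{|q|\leq 1/2\}$.

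\subsection{The Hodge bundle}
A \textsl{Hodge subbundle} is a holomorphic subbundle $\cF\subseteq\cV$ of rank two which is opposed at every point of $B^*$ and admissible at every $p_i$.

\begin{proposition}\label{hodge}
There exist Hodge subbundles of arbitrarily negative degree.
\end{proposition}

The proof uses twistor lines. If $a_1,a_2$ span an opposed plane, then so do the vectors
\begin{equation}\label{twistor}
xa_1+y\bar a_2,\qquad xa_2-y\bar a_1
\end{equation}
for every $(x,y)\in\C^2-\{0\}$. In fact, together with their conjugates they have determinant $\pm(|x|^2+|y|^2)^2$ in the basis $a_1,a_2,\bar a_1,\bar a_2$. They define a rational curve of opposed planes, on which the tautological bundle is $\cO(-1)^{\oplus 2}$.

\begin{proof}[Proof of Proposition~\ref{hodge}]
\textit{Step 1: a smooth solution.} For each $i$, choose a plane $F^i$ as in Lemma~\ref{limit}(ii). Since $\det U_i=1$, the local system is orientable. Orient it by means of $F^1$, and choose $F^2,\dots,F^6$ to induce the same orientation. The opposed planes with this orientation form a bundle over $B^*$ whose fiber is connected and simply connected. Hence there is a $C^\infty$ subbundle $\cE_0\subseteq\cV$ which is opposed over $B^*$, is the constant plane $F^i$ near $D_i$, and is flat near one further small disk $D_0$, disjoint from the $D_i$, with center $c$. By patching $\bar\partial$-operators, give $\cE_0$ a holomorphic structure for which its inclusion in $\cV$ is holomorphic near $D_1,\dots,D_6$.

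Let $m\geq 0$. Choose a smooth map $(x:y)\colon D_0\to\PP^1$ of degree $m$ which equals $(1:0)$ near $\partial D_0$, and modify the subbundle $\cE_0$ over $D_0$ by \eqref{twistor}. This changes its degree by $-2m$. So the new subbundle is smoothly isomorphic to $\cE=\cE_0(-mc)$, by an isomorphism which is the identity outside $D_0$. We obtain a smooth section $s$ of the holomorphic bundle $\cH=\mathcal{H}om(\cE,\cV)$. It is everywhere injective, its image is opposed over $B^*$, and near $D_i$, $i\geq 1$, it is holomorphic with image $F^i$. Take $m$ so large that $H^1(\PP^1;\cH)=0$.

\smallskip
\textit{Step 2: the allowed residues.} For $b\in B^*$, call an element of $\cH_b$ \textsl{good} if it is injective with opposed image. Call $R\in\cH_b$ \textsl{allowed} if $xs(b)+yR$ is good for all $(x,y)\neq 0$. The allowed elements form an open subset of the total space of $\cH|B^*$, and by \eqref{twistor} this subset meets every fiber. Hence $\cH$ has local holomorphic frames consisting of allowed elements.

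Let $z$ be an affine coordinate on $\PP^1-\{p_1\}$. Using a partition of unity, write
$$\bar\partial s=\sum_{\alpha=1}^n\mu_\alpha R_\alpha\,d\bar z.$$
Here $\mu_\alpha$ is a smooth function supported in the interior of a compact set $C_\alpha$ disjoint from $D_1,\dots,D_6$, and $R_\alpha$ is a holomorphic section of $\cH$ near $C_\alpha$ which is allowed at every point. By compactness, every continuous section $r$ of $\cH$ with sufficiently small sup norm has the following properties.
\begin{enumerate}
\item[(a)] Outside $D_1,\dots,D_6$, the section $s+r$ is good.
\item[(b)] On $C_\alpha$, the section $x(s+r)+yR_\alpha$ is good for all $(x,y)\neq 0$.
\item[(c)] On $D_i$, $i\geq 1$, the image $F$ of $s+r$ is an admissible plane with $\|A_F\|<\log 2/2\pi$. By Lemma~\ref{limit}(i), $s+r$ is therefore good on $D_i-\{p_i\}$.
\end{enumerate}

\smallskip
\textit{Step 3: replacing $\bar\partial s$ by poles.} Divide the $z$-plane into squares $Q$ of side $\delta$. Inside each $Q$ choose disjoint closed disks $Q_1,\dots,Q_n$ of radius $\varepsilon=\delta/3n$, with centers $z_{Q,\alpha}$. The numbers
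$$c_{Q,\alpha}=\frac1{\pi\varepsilon^2}\int_Q\mu_\alpha\,dA$$
are bounded independently of $\delta$. Define $h_\alpha$ to be
$$c_{Q,\alpha}\left(\frac{\varepsilon^2}{z-z_{Q,\alpha}}-(\bar z-\bar z_{Q,\alpha})\right)$$
on each $Q_\alpha$, and to be zero elsewhere. This expression vanishes on $\partial Q_\alpha$, so $h_\alpha$ is locally Lipschitz away from its finitely many poles. The $h_\alpha$ have disjoint supports, and for small $\delta$ the support of $h_\alpha$ lies in $C_\alpha$. Away from the poles, $\bar\partial(s+\sum_\alpha h_\alpha R_\alpha)$ is equal to
$$\omega_\delta=\sum_\alpha\Big(\mu_\alpha-\sum_Qc_{Q,\alpha}\mathbf 1_{Q_\alpha}\Big)R_\alpha\,d\bar z.$$
The functions in parentheses are uniformly bounded and have integral zero on every square. Hence $\omega_\delta\to 0$ weakly in $L^4$ as $\delta\to 0$.

Since $H^1(\PP^1;\cH)=0$, the elliptic operator $\bar\partial\colon W^{1,4}\to L^4$ has a bounded right inverse. The inclusion of $W^{1,4}$ in $C^0$ is compact. Thus there are sections $r_\delta$ with $\bar\partial r_\delta=-\omega_\delta$ and $r_\delta\to 0$ uniformly. Fix $\delta$ so small that $r_\delta$ satisfies (a), (b) and (c), and put
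$$\sigma=s+r_\delta+\sum_\alpha h_\alpha R_\alpha.$$
Then $\sigma$ is a meromorphic section of $\cH$ with simple poles. At each point at most one $h_\alpha$ is nonzero, so $\sigma$ is good at every point of $B^*$ which is not a pole. At a pole, its residue is a nonzero multiple of some $R_\alpha$, which is again good. So if $P$ is the divisor of poles, then $\sigma$ maps $\cE(-P)$ isomorphically onto a Hodge subbundle. Its degree is at most $\deg\cE_0-2m$.
\end{proof}

\subsection{The total space}
Let $\cF$ be a Hodge subbundle. Dividing $\cV/\cF$ by the local system gives a family of tori over $B^*$. Complete it at the $p_i$ by Proposition~\ref{model}, and call the result $J\to\PP^1$. It has a zero section.

Let $D'$ be the closure of $\PP^1-D$, and write $D'=\{|w|\leq 1\}$. Near $D'$ the local system is trivial with fiber $\Lambda$. Translation by $(\log w/2\pi i)u_4$ is a single-valued holomorphic automorphism of $J$ over a neighborhood of $D'$ with the point $w=0$ removed. Use this automorphism to glue $J|\{w\neq 0\}$ to the part of $J$ over a neighborhood of $D'$. The result is a compact complex threefold $f\colon X\to\PP^1$.

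\begin{theorem}\label{examples}
The threefold $X$ is a complex six-sphere of type $2+\deg(\cV/\cF)$. In particular, there are complex six-spheres of arbitrarily large type.
\end{theorem}

\begin{proof}
Outside the singular loci of the six special fibers, $f$ is a submersion with vertical tangent bundle $f^*(\cV/\cF)$. This follows from Proposition~\ref{model}(ii), since translations preserve the invariant vector fields. The excluded set has codimension two, so $K_X\cong f^*(K_{\PP^1}\otimes\det(\cV/\cF)^{-1})$. This gives the type, which is unbounded by Proposition~\ref{hodge}.

Let $T=f^{-1}(b_0)$ and $X_D=f^{-1}(D)$, and let $Y_i$ be the preimage of a small disk around $p_i$. Up to homotopy, $X_D$ is obtained by gluing the $Y_i$ along $T$. By van Kampen's theorem, Proposition~\ref{model}(iii) and Lemma~\ref{matrices}(ii), the group $\pi_1(X_D)=\Lambda/\sum_iN_i\Lambda$ is generated by $u_4$. It surjects onto $\pi_1(X)$. The zero section over $D'$ is a disk in $X$. Its boundary is the product of $u_4^{\pm1}$ and the boundary of the zero section over $D$. Hence $\pi_1(X)=1$.

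Next we compute $H_2(X)$. By Proposition~\ref{model}(iii), $H_1(Y_i,T)=0$, and the boundary map identifies $H_2(Y_i,T)$ with $N_i\Lambda$. By excision, $H_j(X_D,T)=\bigoplus_iH_j(Y_i,T)$ and $H_j(X,X_D)=H_{j-2}(T)$. So the exact sequence of the triple $(X,X_D,T)$ reads
$$\Lambda\xrightarrow{\ \partial\ }\bigoplus_iN_i\Lambda\to H_2(X,T)\to\Z\to 0.$$
The class $\partial x$ is swept out by carrying a loop of class $x$ around $\partial D$. Decomposing $\partial D$ into the $\lambda_i$, we see that its $i$th component is, up to sign, $N_iU_{i+1}\cdots U_6x$. If $\partial x$ is divisible by a prime $p$, then by descending induction $x$ is fixed modulo $p$ by every $U_i$. By Lemma~\ref{matrices}(iii), $x\in p\Lambda$. Thus $\partial$ is injective with torsion free cokernel, and $H_2(X,T)$ is free of rank $(7-4)+1=4$.

The map $H_2(X,T)\to H_1(T)\cong\Z^4$ is surjective because $H_1(X)=0$, so it is an isomorphism. Therefore $H_2(T)\to H_2(X)$ is surjective. But this map is invariant under the monodromy, so it is zero by Lemma~\ref{matrices}(iv). Hence $H_2(X)=0$.

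By Poincar\'e duality, $H_4(X)=H_5(X)=0$ and $H_3(X)$ is free. By Proposition~\ref{model}(i), the Euler characteristic of $X$ is $2$, so that $H_3(X)=0$. Thus $X$ is a homotopy sphere. Every smooth homotopy six-sphere is diffeomorphic to $S^6$ \cite{Smale}, \cite{KM}.
\end{proof}

\section{The deformation argument}

\subsection{The basic setup}
Let $\pi\colon\cX\to\Delta$ be a proper holomorphic submersion onto a disk with coordinate $t$, whose fibers $X_t$ are complex six-spheres. Fix $e\geq 1$. The integral cohomology of $\cX$ and of $X_t$ vanishes in degrees one and two. By the exponential sequence, $\Pic\cX=H^1(\cX;\cO)$ and $\Pic X_t=H^1(X_t;\cO)$ are complex vector spaces, and so line bundles have unique roots. Let $L$ be the line bundle on $\cX$ with $L^e\cong K_{\cX/\Delta}^{-1}$, and let $L_t=L|X_t$. If $X_t$ has type $e$, with fibration $f_t$, then necessarily $L_t\cong f_t^*\cO(1)$.

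\begin{lemma}\label{pencil}
Suppose that $s_0,s_1\in H^0(\cX;L)$ have no common zero and are linearly independent on every fiber. If the map $(s_0:s_1)$ is a fibration by tori on one fiber $X_t$, then every $X_t$ has type $e$.
\end{lemma}

\begin{proof}
The sections define a map $g\colon\cX\to\PP^1$ with $L\cong g^*\cO(1)$, whose restriction $g_t$ to each $X_t$ is nonconstant. In particular $K_{X_t}\cong g_t^*\cO(-e)$. The regular values of the proper map $(g,\pi)$ form a connected subset of $\PP^1\times\Delta$. So all smooth fibers of all the $g_t$ are diffeomorphic to a torus. They have trivial canonical bundle, and hence are complex tori.
\end{proof}

\subsection{Small deformations}

\begin{proposition}\label{open}
If $X_0$ has type $e\geq 3$, then so does $X_t$ for all small $t$.
\end{proposition}

\begin{proof}
Let $f_0\colon X_0\to\PP^1$ be the fibration, and let $X^{(n)}\subseteq\cX$ be the subspace defined by $t^{n+1}$. We construct inductively compatible maps $f^{(n)}\colon X^{(n)}\to\PP^1$, with $f^{(0)}=f_0$, such that $L|X^{(n)}\cong f^{(n)*}\cO(1)$.

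Suppose that $f^{(n)}$ is given. The obstruction to extending it to $X^{(n+1)}$ is a class $\xi\in H^1(X_0;f_0^*\Theta_{\PP^1})$. Let $b$ be a regular value of $f_0$, let $z$ be a coordinate centered at $b$, and let $\theta\in H^1(T_b;\Theta)$ be the Kodaira-Spencer class of $\partial/\partial z$. We claim that
\begin{equation}\label{cup}
(\xi|T_b)\smile\theta=0\quad\text{in } H^2(T_b;\Theta).
\end{equation}

To see this, cover $T_b$ by charts of $\cX$ with coordinates $(w_i,z_i,t)$, where $w_i$ has two components and $z_i\equiv z\circ f^{(n)}\bmod t^{n+1}$. Modulo $t^{n+2}$, the transition functions have the form
$$z_j=z_i+t^{n+1}\xi_{ij},\qquad w_j=g_{ji}(w_i,z_i,t).$$
On $T_b$, the functions $\xi_{ij}$ represent $\xi|T_b$, and the vector fields $\theta_{jk}=(\partial g_{kj}/\partial z)\cdot\partial/\partial w_k$ represent $\theta$. The cocycle condition, evaluated at $z_i=0$, says that
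$$g_{ki}(w_i,0,t)-g_{kj}\big(g_{ji}(w_i,0,t),0,t\big)\equiv t^{n+1}\xi_{ij}\frac{\partial g_{kj}}{\partial z}\mod t^{n+2}.$$
Modulo $t^{n+1}$, the $g_{ji}(\cdot,0,t)$ are the transition functions of the fiber of $f^{(n)}$ over $b$, which is a deformation of $T_b$ over $\C[t]/(t^{n+1})$. The formula shows that $\xi_{ij}\theta_{jk}$ represents the obstruction to extending this deformation to the next order. Tori are unobstructed, and \eqref{cup} follows.

If $\theta$ has rank two, then $\theta=\eta_1\otimes v_1+\eta_2\otimes v_2$, where the $\eta_j$ are a basis of $H^1(T_b;\cO)$ and the $v_j$ are a basis of $H^0(T_b;\Theta)$. Then \eqref{cup} says that $(\xi|T_b)\wedge\eta_j=0$ for $j=1,2$, so that $\xi|T_b=0$. By Proposition~\ref{rank}, this holds for a nonempty open set of $b$. Hence $\xi=0$ by Corollary~\ref{detect}, and an extension $f^{(n+1)}$ exists.

The line bundle $M=L^{-1}\otimes f^{(n+1)*}\cO(1)$ on $X^{(n+1)}$ is trivial on $X^{(n)}$, so it comes from a class $\eta\in H^1(X_0;\cO)$. Let $T_b^{(n+1)}$ be the fiber of $f^{(n+1)}$ over a regular value $b$. By adjunction, $M^e|T_b^{(n+1)}$ is the relative canonical bundle of an infinitesimal deformation of a torus, so it is trivial. The map $H^1(T_b;\cO)\to\Pic T_b^{(n+1)}$ is injective, since the global units on the thickening of order $n$ come from $\C[t]/(t^{n+1})$ and so lift. Thus $e\eta|T_b=0$. By Corollary~\ref{detect} again, $\eta=0$. This completes the induction.

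It follows that every section $s$ of $L_0$ lifts to every $X^{(n)}$. The obstruction to extending $s$ to a neighborhood of $X_0$ is its image under the connecting map $H^0(X_0;L_0)\to(R^1\pi_*L)_0$. Since $s$ lifts to $X^{(n)}$, this image lies in $t^n(R^1\pi_*L)_0$. As $n$ is arbitrary, it is zero by Krull's intersection theorem. So the two sections defining $f_0$ extend. After shrinking $\Delta$, they satisfy the hypotheses of Lemma~\ref{pencil}.
\end{proof}

\subsection{Limits}
The difficulty in passing to a limit is that the pencil might acquire base points. The following lemma rules this out. Its method is that of \cite{CDP}, and it is here that we use the fact that the Euler characteristic of $S^6$ is not zero.

\begin{lemma}\label{base}
Let $X$ be a complex six-sphere, and let $s_0,s_1$ be linearly independent sections of a line bundle $L$ on $X$. Let $G_\lambda$, $\lambda\in\PP^1$, be the divisors in the pencil which they span. Suppose that every $G_\lambda$ is connected, and that every irreducible component of $Z=\{s_0=s_1=0\}$ has dimension two. Then $Z$ is empty.
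\end{lemma}

\begin{proof}
We begin with an observation. Let $S$ be a reduced divisor, let $A$ be an effective divisor which meets every component of $S$ and contains none, and let $B$ be a vector bundle on $X$. Then
\begin{equation}\label{vanish}
H^0(S;B(-kA))=0\quad\text{for } k\gg 0.
\end{equation}
Indeed, these spaces form a decreasing sequence of subspaces of the finite dimensional space $H^0(S;B)$. A section which lies in all of them vanishes near $A\cap S$, and hence on every component of $S$.

Assume that $Z\neq\emptyset$. Write $G_\lambda=A+S_\lambda$, where $A$ is the fixed part. The support of $A$ is $Z$, and $S_\lambda\neq 0$. By Bertini's theorem there is a finite set $\Sigma\subseteq\PP^1$ such that, for $\lambda\notin\Sigma$, the divisor $S_\lambda$ has no component in $Z$ and is smooth outside $Z$. Since $G_\lambda$ is connected, every component of such an $S_\lambda$ meets $Z$.

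Let $\mathcal P$ be the finite set of prime divisors which occur in $A$ or in some $G_\lambda$ with $\lambda\in\Sigma$. Each $Y\in\mathcal P$ is a component of a member of the pencil with reducible support. By connectedness, $Y$ meets another prime divisor.

\smallskip
\noindent\textit{Claim.} For every vector bundle $B$, there is an $M\in\Pic X$ such that $H^0(G_\lambda;B\otimes M)=0$ for all $\lambda\in\PP^1$.

\smallskip
Let $\Gamma\subseteq\Pic X$ be the countable group generated by $L$ and the $\cO(Y)$, $Y\in\mathcal P$. For $Y\in\mathcal P$ and $M'\in\Gamma$, the set of $M$ with $H^0(Y;B\otimes M'\otimes M)\neq 0$ is an analytic subset of the vector space $\Pic X$. It is a proper subset, by \eqref{vanish} applied to a prime divisor which meets $Y$. Choose $M_0$ outside all of these subsets. If $G$ is an effective divisor with components in $\mathcal P$, then $\cO_G$ has a filtration whose quotients have the form $M'|Y$. Hence
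$$H^0(G;B\otimes M'\otimes M_0)=0\quad\text{for all } M'\in\Gamma.$$

Put $M_k=M_0(-kA)$. By the last formula, $H^0(G_\lambda;B\otimes M_k)=0$ for $\lambda\in\Sigma$ and all $k$. For $\lambda\notin\Sigma$, we use the exact sequence
$$0\to\cO_A(-S_\lambda)\to\cO_{G_\lambda}\to\cO_{S_\lambda}\to 0.$$
Since $\cO(-S_\lambda)\cong L^{-1}(A)$ lies in $\Gamma$, the space $H^0(G_\lambda;B\otimes M_k)$ injects into $H^0(S_\lambda;B\otimes M_k)$. Let $\Sigma_k$ be the set of $\lambda\notin\Sigma$ for which the latter space is nonzero. The $\Sigma_k$ decrease, and by \eqref{vanish} their intersection is empty. By semicontinuity for the flat family of the $S_\lambda$ over $\PP^1$, each $\Sigma_k$ is either finite or all of $\PP^1-\Sigma$. Hence $\Sigma_k$ is empty for large $k$, which proves the claim.

\smallskip
The set of $M$ for which the conclusion of the claim fails is the projection of an analytic subset of $\PP^1\times\Pic X$. So it is a proper analytic subset of $\Pic X$. By Serre duality on the divisor $G_\lambda$,
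$$H^2(G_\lambda;\Theta_X\otimes M)^*\cong H^0(G_\lambda;\Omega^1_X\otimes K_X\otimes L\otimes M^{-1}).$$
Apply the claim to $\Theta_X$ and to $\Omega^1_X\otimes K_X\otimes L$. We find one $M$ for which $H^0$ and $H^2$ of $(\Theta_X\otimes M)|G_\lambda$ vanish for all $\lambda$.

On $X$, all Chern classes of degrees two and four vanish, and $c_3(X)=2$. So the Riemann-Roch theorem gives
\begin{equation}\label{RR}
\chi(X;\Theta_X\otimes M')=\tfrac12c_3(X)=1
\end{equation}
for every line bundle $M'$. In particular $\chi(G_\lambda;\Theta_X\otimes M)=1-1=0$, and $H^1(G_\lambda;\Theta_X\otimes M)$ vanishes as well. Hence the multiplication map
$$xs_0+ys_1\colon H^j(X;\Theta_X\otimes M\otimes L^{-1})\to H^j(X;\Theta_X\otimes M)$$
is an isomorphism for all $j$ and all $(x,y)\neq 0$. Its determinant is a homogeneous polynomial in $x$ and $y$ of degree $h^j(X;\Theta_X\otimes M)$ without nontrivial zeros. So this degree is zero for every $j$, contradicting \eqref{RR}.
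\end{proof}

\begin{proposition}\label{closed}
Suppose that $X_{t_n}$ has type $e$ for a sequence of nonzero $t_n$ tending to $0$. Then $X_0$ has type $e$.
\end{proposition}

\begin{proof}
The sheaf $\pi_*L$ is coherent and torsion free, hence free. Its rank is $h^0(X_t;L_t)$ for all $t$ outside a discrete set, and so its rank is two. Let $s_0,s_1$ be a basis. These sections are linearly independent on every fiber $X_c$, since a section which vanishes on $X_c$ is divisible by $t-c$. In particular they form a basis of $H^0(X_{t_n};L_{t_n})$, so they define the fibration of $X_{t_n}$ and have no common zero there.

Let $Z=\{s_0=s_1=0\}\subseteq\cX$. Then $\pi(Z)$ is a proper analytic subset of $\Delta$, and after shrinking we may assume that $Z\subseteq X_0$. Now $Z$ is defined by two equations in a fourfold and is not all of $X_0$. So each of its components has dimension two.

For $(x,y)\neq 0$, the divisor of $xs_0+ys_1$ is proper and flat over $\Delta$, and its fibers over the $t_n$ are connected. Its fiber over $0$ is then connected too. Indeed, if it were the union of two disjoint nonempty compact sets, then the nearby fibers would lie in the union of two disjoint neighborhoods of these sets, and would meet both because flat maps are open.

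Thus Lemma~\ref{base} applies to $X_0$, and $Z$ is empty. The proposition now follows from Lemma~\ref{pencil}.
\end{proof}

\subsection{The main theorem}
Two compact complex manifolds are \textsl{deformation equivalent} if they are related by the equivalence relation generated by being fibers of one proper smooth morphism onto a connected complex space.

\begin{theorem}\label{main}
For infinitely many integers $e\geq 3$ there is a complex six-sphere of type $e$. Every compact complex manifold which is deformation equivalent to a complex six-sphere of type $e\geq 3$ again has type $e$. Consequently, the complex structures on $S^6$ fall into infinitely many deformation classes.
\end{theorem}

\begin{proof}
The first statement is Theorem~\ref{examples}. Any two points of a connected complex space can be joined by a finite chain of holomorphic disks, so for the second statement it suffices to consider a family $\cX\to\Delta$. By Ehresmann's theorem, all of its fibers are complex six-spheres. The set of $t$ for which $X_t$ has type $e$ is open by Proposition~\ref{open} and closed by Proposition~\ref{closed}. If it is nonempty, it is therefore all of $\Delta$. Finally, the type is recovered from $h^0(K^{-1})=e+1$, so different values of $e$ give different classes.
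\end{proof}

\section{Concluding remarks}

The almost complex structures on $S^6$ with a given orientation are the sections of a bundle with fiber homotopy equivalent to $SO(6)/U(3)\cong\PP^3$. Since $\pi_6(\PP^3)=0$, they form a connected space. The integrable structures behave very differently.

\begin{corollary}
The space of integrable complex structures on $S^6$, with the $C^\infty$ topology, has infinitely many connected components. So does its quotient by the diffeomorphism group.
\end{corollary}

\begin{proof}
By Kuranishi's theorem \cite{Kuranishi}, all integrable structures close enough to a given one occur as fibers of a single family over a connected complex space. So the deformation classes are open subsets, and they are invariant under diffeomorphisms. Now apply Theorem~\ref{main}.
\end{proof}

\begin{remark}
(i) Theorem~\ref{main} also shows that a complex six-sphere without nonconstant meromorphic functions, if one exists, cannot be reached by deforming a sphere of type $e\geq 3$.

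\smallskip\noindent
(ii) The hypothesis $e\geq 3$ enters only through Proposition~\ref{rank}. That proposition fails for $e=2$, as the product of $\PP^1$ with a torus shows. We make no claim about the deformation classes of the spheres in \cite{AC}, \cite{V1}, \cite{V2} and \cite{LR}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BS} C.~B\u anic\u a and O.~St\u an\u a\c sil\u a, \textit{Algebraic Methods in the Global Theory of Complex Spaces}, Wiley, 1976.

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven, \textit{Compact Complex Surfaces}, second edition, Springer, 2004.

\bibitem{CDP} F.~Campana, J.-P.~Demailly and T.~Peternell, The algebraic dimension of compact complex threefolds with vanishing second Betti number, \textit{Compositio Math.} \textbf{112} (1998), 77--91.

\bibitem{Catanese} F.~Catanese, Deformation in the large of some complex manifolds, I, \textit{Ann. Mat. Pura Appl.} \textbf{183} (2004), 261--289.

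\bibitem{AC} Claude and L.~Alp\"oge, The $(3,4,\infty)$ modular family of $2$-tori, completed at its three special points, is a complex structure on $S^6$, manuscript, 2026, \texttt{https://alpo.ge/s6.pdf}.

\bibitem{Donaldson} S.~K.~Donaldson, The approximation of instantons, \textit{Geom. Funct. Anal.} \textbf{3} (1993), 179--200.

\bibitem{Engel} P.~Engel, Complex structures on $S^6$, arXiv:2609.38442.

\bibitem{Friedman} R.~Friedman, The $\partial\bar\partial$-lemma for general Clemens manifolds, \textit{Pure Appl. Math. Q.} \textbf{15} (2019), 1001--1028.

\bibitem{Gournay} A.~Gournay, A Runge approximation theorem for pseudo-holomorphic maps, \textit{Geom. Funct. Anal.} \textbf{22} (2012), 311--351.

\bibitem{KM} M.~Kervaire and J.~Milnor, Groups of homotopy spheres: I, \textit{Ann. of Math.} \textbf{77} (1963), 504--537.

\bibitem{Kuranishi} M.~Kuranishi, New proof for the existence of locally complete families of complex structures, in \textit{Proceedings of the Conference on Complex Analysis (Minneapolis, 1964)}, Springer, 1965, 142--154.

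\bibitem{LR} W.~Liu and S.~Rollenske, Yet another family of complex structures on $S^6$, arXiv:2609.33826.

\bibitem{Mumford} D.~Mumford, An analytic construction of degenerating abelian varieties over complete rings, \textit{Compositio Math.} \textbf{24} (1972), 239--272.

\bibitem{Raynaud} M.~Raynaud, Sp\'ecialisation du foncteur de Picard, \textit{Publ. Math. IH\'ES} \textbf{38} (1970), 27--76.

\bibitem{Smale} S.~Smale, On the structure of manifolds, \textit{Amer. J. Math.} \textbf{84} (1962), 387--399.

\bibitem{V1} J.~Viaclovsky, A two-parameter family of complex structures on $S^6$, arXiv:2609.33785.

\bibitem{V2} J.~Viaclovsky, Combs and complex structures on the six-sphere, arXiv:2610.10451.

\end{thebibliography}

\end{document}
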